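\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\tH}{\widetilde{\mathbf{H}}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
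\newcommand{\cT}{\mathcal{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title[Homogeneous Spaces, Base Change, and Rational Points]{Homogeneous Spaces, Base Change,\\ and the Growth of Rational Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety over a number field $k$ on which a connected linear algebraic group acts with a dense orbit~$U$. Suppose that $U$ has a rational point and connected stabilizers. For a big line bundle $L$, let $N(B)$ be the number of points in $U(k)$ of $L$-height at most~$B$.

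We prove that $\log N(B)/\log B$ converges to the geometric invariant $a(X,L)$ predicted by Batyrev and Manin, and that this remains true after any thin set is removed. No further hypothesis is made on the group, the stabilizer, the compactification or the field. In particular, the exponent is invariant under base change. For Fano varieties we also prove the upper bound of Manin's conjecture with the predicted power of $\log B$. The lower bound comes from a random walk on the space of lattices whose steps are taken at split primes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and Main Results}

\subsection{Background and Motivation}
This paper concerns the conjecture of Batyrev and Manin on the exponent of growth of rational points, for compactifications of homogeneous spaces. Let $X$ be a smooth, projective, geometrically integral variety of positive dimension over a number field~$k$. A line bundle $L$ on $X$ determines a height function $H_L \colon X(k) \to \R_{>0}$, relative to $k$ and unique up to bounded factors. For $\Sigma \subset X(k)$ put
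\[
N(\Sigma,L,B) = \lvert \{ x \in \Sigma \mid H_L(x) \leq B \} \rvert .
\]
The conjecture compares an arithmetic invariant with a geometric one.

\begin{definition*}
Let $L$ be big. We denote by $\alpha(\Sigma,L)$ the abscissa of convergence of the height zeta function $\sum_{x \in \Sigma} H_L(x)^{-s}$. For infinite $\Sigma$ it equals $\limsup_{B\to\infty} \log N(\Sigma,L,B)/\log B$. We put
\[
a(X,L) = \min \{ t \in \R \mid K_X + tL \text{ is pseudo-effective} \}.
\]
We let $b(X,L)$ be the codimension of the smallest face of the pseudo-effective cone of $X$ over $k$ that contains $K_X + a(X,L)L$.
\end{definition*}

For ample $L$, Batyrev and Manin~\cite{BM} conjectured that, given $\varepsilon>0$, one has $\alpha(U(k),L) \leq a(X,L)+\varepsilon$ on some dense open set~$U$. For Fano varieties they conjectured the equality $\alpha(U(k),L) = a(X,L)$, once $U$ is small enough and $k$ is large enough. A finer statement, known as Manin's conjecture, predicts an asymptotic formula $cB^{a}(\log B)^{b-1}$ outside a thin set; see~\cite{Pe}.

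Equivariant compactifications of homogeneous spaces $\bG/\bH$ have been a principal testing ground. Asymptotic formulae are known for flag varieties~\cite{FMT}, toric varieties~\cite{BT}, compactifications of vector groups~\cite{CLT1}, two-sided compactifications of unipotent groups~\cite{ST}, wonderful compactifications of adjoint groups~\cite{GMO,STT}, and certain spherical varieties~\cite{BBDG}. The work closest to ours is that of Gorodnik and Oh~\cite{GO}. They find the order of magnitude of the counting function when $\bG$ is semi-simple, $\bH$ is a semi-simple maximal connected subgroup, and $\bG(k_v)$ is transitive on the $k_v$-points for almost all~$v$. Further semi-simple pairs are treated in~\cite{GTT,Y}.

These results depend on special features of the pair $(\bG,\bH)$. Already for trivial $\bH$ the height is invariant on one side only, which obstructs the spectral methods; see~\cite{TT} for compactifications of the $ax+b$ group and~\cite{TBT} for one of $\PGL_2$. We know of no earlier determination of the exponent for arbitrary compactifications, even when $\bG = \SL_n$ and $\bH=1$.

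\subsection{Discussion of Main Results}
The main theorem proves the conjectured equality for all groups and all connected stabilizers, with no need to enlarge the field.

\begin{thm}\label{thm:main}
Let $\bG$ be a connected linear algebraic group over a number field $k$, acting on a smooth projective variety $X$ of positive dimension with a dense open orbit~$U$. Suppose that $U(k) \neq \varnothing$ and that the stabilizers of points of $U$ are connected. Then, for every big line bundle $L$ on $X$ and every thin set $Z \subset X(k)$, possibly empty,
\[
\lim_{B \to \infty} \frac{\log N(U(k) \smallsetminus Z,L,B)}{\log B} = a(X,L).
\]
\end{thm}

The upper bound can be sharpened to the order of magnitude in Manin's conjecture.

\begin{thm}\label{thm:sharp}
In the situation of Theorem~\textup{\ref{thm:main}}, suppose that $X$ is Fano or that $L=-K_X$. Then, for $B \geq 2$,
\[
N(U(k),L,B) \ll B^{a(X,L)} (\log B)^{b(X,L)-1}.
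\]
For $L=-K_X$ the right-hand side is $B (\log B)^{\rk \Pic X - 1}$.
\end{thm}

Connectedness cannot be dropped from Theorem~\ref{thm:sharp}. The Hilbert scheme of two points on $\PP^1 \times \PP^1$ has Picard rank $3$ and a dense orbit under $\PGL_2 \times \PGL_2$, but this orbit has $\gg B(\log B)^3$ points of anticanonical height at most $B$; see~\cite{LR}. We do not prove an asymptotic formula, and our lower bound does not detect the power of $\log B$.

Theorem~\ref{thm:main} applies to an equivariant resolution of any orbit closure in a projective space, with $L$ the pull-back of $\mathcal{O}(1)$. This gives the following base change statement in the setting of~\cite{GO}.

\begin{cor}\label{cor:orbit}
Let $V$ be a representation of a connected linear algebraic group over $k$. Let $U \subset \PP(V)$ be the orbit of a rational point with connected stabilizer, and suppose that $\dim U>0$. Then the number of points in $U(k)$ of height at most $B$ is $B^{a+o(1)}$, where $a$ depends only on the embedded variety $U$ over~$\bar k$. In particular, $a$ is unchanged under finite extensions of~$k$.
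\end{cor}

\medskip

The idea that split primes decide a growth exponent appears in the work of Avni, Klopsch, Onn and Voll~\cite{AKOV} on the representation growth of arithmetic groups. To show that an abscissa of convergence is a geometric invariant, they do not compute local factors. They determine them only up to uniform constants, in terms of monomials attached to geometric data. The resulting upper estimate holds at almost every prime. By the theorems of Lang--Weil and Chebotarev it is attained on a set of primes of positive density, and such a set already decides the abscissa. Our local estimates are similar in spirit. Lemma~\ref{lem:local.upper} bounds local factors at almost all places, and the lower bound is built from completely split primes alone, each contributing a monomial up to a constant (Lemma~\ref{lem:local.lower}). For adelic volumes of height balls, the dependence of the local factors on the geometry of the boundary is known from~\cite{CLT2}.

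The difficulty is that a height zeta function has no Euler product, so local information must be converted into information on rational points. For the upper bound we lift to universal torsors, as in~\cite{Sal}, and keep track of all heights at once, as in~\cite{Pe}. The torsors turn out to be fibered into homogeneous spaces whose stabilizers have no characters. On these, Weil's mean value formula~\cite{W} applies, and we sum over orbits in the manner of~\cite{BR}.

For the lower bound we must show that adeles of the appropriate height do not escape into the cusps of $\bG(\A)/\bG(k)$. We choose an adele at random, a bounded number of primes at a time. The steps are modeled on arcs in $\bG$, such as those used in~\cite{LV} to describe invariant valuations. We mix them in proportions given by a linear form that is non-negative on effective divisors. The main new point is that this positivity prevents a generic round of steps from shrinking any given rational subspace (Proposition~\ref{prop:arcs}). A convexity argument of the kind used in~\cite{EM} then shows that only one flag of subspaces needs attention at any time. No equidistribution theorem is needed.

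\medskip

\noindent\textbf{Organization.}
Section~\ref{sec:reduction} derives the main results from Theorems~\ref{thm:box} and~\ref{thm:lower}. The first of these is proved in Section~\ref{sec:torsors}. Section~\ref{sec:arcs} contains the geometric input for the second, whose proof is completed in Section~\ref{sec:random}.

\medskip

\noindent\textbf{Notation.}
\begin{itemize}
\item[$\circ$] Bold capitals denote algebraic groups, and $\oX$ is the base change of $X$ to~$\bar k$. Picard groups are written additively.
\item[$\circ$] $\A$ is the adele ring of $k$. For a finite set $S$ of places, $k_S=\prod_{v\in S}k_v$, and $O_S$ is the ring of $S$-integers.
\item[$\circ$] A finite place $v$ has ring of integers $O_v$ and residue field $\F_v$ of size~$q_v$.
\item[$\circ$] A linear algebraic group is \emph{character-free} if it is connected and has no non-trivial geometric characters. Equivalently, it is an extension of a connected semi-simple group by a connected unipotent group.
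\end{itemize}

\section{Reduction of the Main Results to Theorems~\ref{thm:box} and~\ref{thm:lower}}\label{sec:reduction}

From now on $k$, $\bG$, $X$ and $U$ are as in Theorem~\ref{thm:main}. We fix $x_0 \in U(k)$, with stabilizer~$\bH$. The variety $\oX$ is unirational. Hence $\Pic \oX$ is a free abelian group of finite rank, equal to the group of numerical classes, and $\bG$ acts trivially on it. Moreover $K_X$ is not pseudo-effective, so $a(X,L)>0$ for big~$L$.

The first theorem bounds the number of points all of whose heights are prescribed up to constants.

\begin{thm}\label{thm:box}
Suppose that $X \smallsetminus U$ is geometrically a divisor with strict normal crossings, possibly empty. There is a map $x \mapsto \xi_x$ from $U(k)$ to $\Hom(\Pic X,\Z)$ with the following properties.
\begin{enumerate}
\item For every $M \in \Pic X$ we have $\log H_M(x) = \xi_x(M) + O_M(1)$.
\item Uniformly in $\xi$, we have $\lvert \{ x \in U(k) \mid \xi_x = \xi \} \rvert \ll e^{\xi(-K_X)}$.
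\end{enumerate}
\end{thm}

The second theorem produces points. Call a homomorphism $\xi \colon \Pic \oX \to \Z$ \emph{movable} if it is non-zero and takes non-negative values on effective classes. It need not be Galois invariant. A movable $\xi$ is positive on big classes, because these lie in the interior of the pseudo-effective cone.

\begin{thm}\label{thm:lower}
Let $k=\Q$, let $L \in \Pic X$, and let $\xi$ be movable. After replacing $\xi$ by a positive multiple, there exist $c>0$ and compact sets $C_\ell \subset \bG(\Q_\ell)$, one for each prime $\ell$, with the following property. For every $J \in \N$ and every real $P$ that is large enough in terms of $J$, there is a set $\Gamma \subset \bG(\Q)$ such that
\begin{enumerate}
\item $\lvert \Gamma x_0 \rvert \geq P^{J\xi(-K_X)-c}$,
\item $H_L(\gamma x_0) \leq P^{J\xi(L)+c}$ for all $\gamma \in \Gamma$,
\item $\Gamma \subset C_\ell$ for all primes $\ell<P$.
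\end{enumerate}
\end{thm}

\begin{lem}\label{lem:heights}
Let $M \in \Pic X$. If a positive multiple of $M$ is effective, then $H_M \gg 1$ on~$U(k)$. If $L$ is big and $M$ is arbitrary, then $\lvert \log H_M(x) \rvert \ll \log B$ for all $B \geq 2$ and all $x \in U(k)$ with $H_L(x) \leq B$.
\end{lem}

\begin{proof}
The base locus of a non-empty complete linear system is a proper $\bG$-stable closed subset, so it does not meet~$U$. The height is bounded below away from the base locus. For the second claim, apply the first to $nL \pm M$ for large~$n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} and of the upper bound in Theorem~\ref{thm:main}]
Write $a=a(X,L)$ and $b=b(X,L)$. By functorial resolution~\cite[Chapter~3]{Kol}, there is a composition $X' \to X$ of blow-ups in smooth $\bG$-stable centers outside $U$ such that Theorem~\ref{thm:box} applies to~$X'$. Identify $\Pic X$ with its pull-back. The exceptional prime divisors over $k$ form a basis of a complement to $\Pic X$ in $\Pic X'$, and each occurs in $K_{X'}-K_X$ with a positive coefficient.

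Let $\Xi_B$ be the set of all $\xi_x \in \Hom(\Pic X',\Z)$ with $x\in U(k)$ and $H_L(x) \leq B$. Then
\begin{equation}\label{eq:sum}
N(U(k),L,B) \ll \sum_{\xi \in \Xi_B} e^{\xi(-K_{X'})}.
\end{equation}
Each $\xi \in \Xi_B$ satisfies $\xi(L) \leq \log B+O(1)$. By Lemma~\ref{lem:heights}, it also satisfies $\xi(M) = O_M(\log B)$ for all $M$, and $\xi(F) \geq -O_F(1)$ for effective~$F$. In particular, $\lvert \Xi_B \rvert \ll (\log B)^{\rk \Pic X'}$. For rational $t>a$ a multiple of $K_{X'}+tL$ is effective, so every term in~\eqref{eq:sum} is $O_t(B^t)$. This proves the upper bound in Theorem~\ref{thm:main}.

Under the hypotheses of Theorem~\ref{thm:sharp}, the smallest face containing $K_X+aL$ is generated by finitely many effective classes. Indeed, for $L=-K_X$ the face is $\{0\}$, and for Fano $X$ the whole cone is so generated, by~\cite[Corollary~1.3.2]{BCHM}. The class $K_X+aL$ lies in the relative interior of the face. Hence
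\[
-K_{X'} = aL - \sum\nolimits_i c_i F_i, \qquad c_i>0,
\]
where the $F_i$ are the generators of the face together with the exceptional divisors. They span a subspace of codimension $b$ in $\Pic X' \otimes \R$. This subspace does not contain $L$, since the face lies in a supporting hyperplane of the cone. Choose a basis of $\Pic X' \otimes \R$ consisting of some of the $F_i$, the class $L$, and $b-1$ further integral classes. An element of $\Xi_B$ is determined by its values on this basis, which are integers. In~\eqref{eq:sum}, summing over the values on the $F_i$ gives $O(1)$, summing over the value on $L$ gives $O(B^a)$, and each remaining value gives $O(\log B)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
The pseudo-effective cone of $\oX$ contains no line. So its dual has non-empty interior, and rational points are dense in the dual. Therefore
\begin{equation}\label{eq:dual}
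a(X,L) = \sup \{ \xi(-K_X)/\xi(L) \mid \xi \text{ movable} \}.
\end{equation}
Fix a movable~$\xi$. The Weil restriction $X_1$ of $X$ to $\Q$, with the action of the Weil restriction of $\bG$, again satisfies our hypotheses. Geometrically, $X_1$ is the product of the conjugates of~$\oX$. It carries a line bundle $L_1$, geometrically the exterior product of the conjugates of $L$, with $H_{L_1} \asymp H_L$ on $X_1(\Q)=X(k)$; see~\cite{Lo}. Restricting line bundles to a general slice $\oX \times \{\mathrm{pt}\}$ and applying $\xi$ gives a movable $\xi_1$ with $\xi_1(L_1)=\xi(L)$ and $\xi_1(K_{X_1}) = \xi(K_X)$. After rescaling $\xi$, Theorem~\ref{thm:lower} thus yields sets $\Gamma \subset \bG(k)$ satisfying (1) and (2). By (3), for any finite set $S$ of finite places and all large $P$, they lie in a fixed compact subset of $\bG(k_S)$.

Since $\bH$ is connected, the orbit map $\bG \to X$ has geometrically integral generic fiber. Hence $Z' = \{ \gamma \in \bG(k) \mid \gamma x_0 \in Z\}$ is thin. The group $\bG$ has weak approximation outside a finite set $S_0$ of places~\cite[Theorem~7.7]{PR}, which we take to contain the infinite places. By~\cite[Theorem~3.5.3]{Se2}, there is a finite set $S$ disjoint from $S_0$ such that $Z'$ misses a non-empty open set $\mathcal{U} \subset \bG(k_S)$. As $\bG(k)$ is dense in $\bG(k_S)$, the compact set above is covered by finitely many sets $\gamma_i^{-1}\mathcal{U}$ with $\gamma_i \in \bG(k)$. So every $x \in \Gamma x_0$ has a translate $\gamma_i x \notin Z$, and $H_L(\gamma_i x) \ll H_L(x)$. For a suitable constant $c'$ and all large $P$ we obtain
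\[
N\big(U(k) \smallsetminus Z,\,L,\,c'P^{J\xi(L)+c}\big) \gg P^{J\xi(-K_X)-c}.
\]
Consequently
\[
\liminf_{B\to\infty} \frac{\log N(U(k) \smallsetminus Z,L,B)}{\log B} \geq \frac{J\xi(-K_X)-c}{J\xi(L)+c}.
\]
Now let $J \to \infty$ and use~\eqref{eq:dual}.
\end{proof}

\section{Local Factors on Universal Torsors}\label{sec:torsors}

This section proves Theorem~\ref{thm:box}. Let $D_1,\dots,D_r$ be the geometric components of $D = X \smallsetminus U$. They form a Galois set, which corresponds to an \'etale $k$-algebra~$\Lambda$. Let $\underline{\Lambda}$ be the affine space over $k$ attached to~$\Lambda$. Over $\bar k$ it has one coordinate for each~$D_i$.

Let $\bT$ be the $k$-torus with character group $\Pic \oX$, and write $\tau^M$ for the value of the character $M$ at~$\tau$. Its rational characters form the group $\Pic X$. The characters $D_i$ define a homomorphism $\delta \colon \bT \to \underline{\Lambda}^\times$, and the norm of $\delta(\tau)$ is~$\tau^D$.

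We recall some facts from~\cite[\S\S2.1 and 2.7]{CTS}. The set $X(k)$ is covered by the images of the rational points of finitely many universal torsors $\pi \colon \cT \to X$ under~$\bT$. Over $\bar k$, such a torsor has trivial Picard group and only constant units. Sections of $M \in \Pic\oX$ are the functions $f$ on $\cT$ of weight $M$, that is, those with $f(\tau y) = \tau^M f(y)$. It suffices to prove Theorem~\ref{thm:box} for the points that lift to one torsor~$\cT$. Put $Y = \pi^{-1}(U)$. We may assume that there is a point $y_0 \in Y(k)$.

\subsection{Fibering the Torsor}
Choose a Levi decomposition $\bG = \bN \rtimes \bM$ over $k$. Let $\bM^{\mathrm{sc}}$ be the simply connected cover of $[\bM,\bM]$. The group $\bG_1 = \bN \rtimes \bM^{\mathrm{sc}}$ is character-free and acts on~$X$.

\begin{prop}\label{prop:fibers}
The action of $\bG_1$ lifts over $k$ to an action on $\cT$ commuting with~$\bT$. There is a smooth $\bG_1$-invariant $k$-morphism $s \colon \cT \to \underline{\Lambda}$ with the following properties.
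\begin{enumerate}
\item We have $s(\tau y) = \delta(\tau)s(y)$ and $Y = s^{-1}(\underline{\Lambda}^\times)$.
\item There is a nowhere vanishing $\bG_1$-invariant relative top form $\omega_s$ for $s$, defined over $k$ and of weight $-K_X-D$.
\item Each geometric fiber over a point with no vanishing coordinate is a single $\bG_1$-orbit. Its stabilizers are isomorphic to a fixed character-free group~$\bH_1$.
\item Each geometric fiber over a point with exactly one vanishing coordinate is irreducible.
\end{enumerate}
\end{prop}

\begin{proof}
We first work over~$\bar k$. Choose a central extension $\bM'$ of $\bM$ by a torus whose derived group is $\bM^{\mathrm{sc}}$, and put $\bG' = \bN \rtimes \bM'$. Then $\bG'/\bG_1$ is a torus, the stabilizers of points of $U$ in $\bG'$ are connected, and $\Pic \bG'=0$. The last property implies that every line bundle on $\oX$ has a $\bG'$-linearization~\cite[\S2.4]{KKLV}. Linearizing a basis of $\Pic \oX$ gives an action of $\tG = \bG' \times \bT$ on~$\cT$. Two lifts of the action of $\bG_1$ commuting with $\bT$ differ by a morphism $\bG_1 \times \oX \to \bT$, and such a morphism is constant. So the lift for $\bG_1$ is unique, and it descends to~$k$.

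The group $\tG$ is transitive on~$Y$. The stabilizer $\tH$ of $y_0$ is isomorphic to the stabilizer of $\pi(y_0)$ in $\bG'$, so it is connected. Let $s_i$ be the unique function on $\cT$ with divisor $\pi^{-1}(D_i)$ and $s_i(y_0)=1$. By uniqueness, $s=(s_1,\dots,s_r)$ is a $k$-morphism to $\underline{\Lambda}$, and each $s_i$ transforms under $\tG$ by a character~$\chi_i$. This character is trivial on $\bG_1$ and equals $D_i$ on~$\bT$, which gives~(1).

The units on $Y$ with value $1$ at $y_0$ are freely generated by the~$s_i$. By Rosenlicht's theorem on units of connected groups, they are also the characters of $\tG$ that are trivial on~$\tH$. Hence $\chi=(\chi_1,\dots,\chi_r)$ identifies the torus $\tG/\bG_1\tH$ with~$\Gm^r$. It follows that the fibers of $s$ over $\Gm^r$ are single $\bG_1$-orbits.

Since $\Pic Y=0$, the homogeneous line bundle attached to any character of $\tH$ is trivial. By Rosenlicht's theorem again, the character extends to~$\tG$. Thus $\bH_1 = \tH \cap \bG_1$ is the common kernel of all characters of~$\tH$. As $\tH$ is connected, this is the product of its unipotent radical and its derived group, which is character-free. The other stabilizers are conjugate to $\bH_1$ in~$\tG$. This proves~(3).

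To prove smoothness, let $y \in \cT$ and $I = \{ i \mid s_i(y)=0\}$. The differentials $ds_i$ with $i \in I$ are linearly independent at $y$, because $D$ has strict normal crossings. As $\chi$ is surjective, $ds$ maps the tangent space of the orbit $\tG y$ onto the span of the coordinate directions outside~$I$. Hence $ds$ is surjective at~$y$.

For (4), let $F$ be the fiber over a point whose only vanishing coordinate is the first. The action map from $\tG \times F$ to the irreducible variety $\{s_1=0,\ s_2\cdots s_r \neq 0\}$ is a torsor under the kernel of $(\chi_2,\dots,\chi_r)$. This kernel is an extension of $\Gm$ by $\bG_1\tH$, so it is connected. Hence $F$ is connected. It is also smooth, so it is irreducible.

Finally, $\cT$ has a nowhere vanishing top form $\omega$. It is unique up to a scalar, so it is $\bG_1$-invariant and can be taken over~$k$. Let $\theta$ be a non-zero rational top form on $X$. The product of $\pi^*\theta$ with the invariant form along the fibers of $\pi$ is $\bT$-invariant. It equals $f\omega$ for a function $f$ with divisor $\pi^*\divi\theta$, and so $f$ has weight~$K_X$. Thus $\omega$ has weight~$-K_X$. Dividing $\omega$ by the pull-back of a constant volume form on $\underline{\Lambda}$ gives~(2).
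\end{proof}

\subsection{Local Factors and a Mean Value Estimate}
Write $\cT_n = s^{-1}(n)$, and let $d$ be the relative dimension of~$s$. Choose a finite set $S$ of places, containing the infinite places and those ramified in $\Lambda$, such that all the above objects extend over~$O_S$. We require that the groups are smooth with connected fibers, that $s$ is smooth, and that $\omega_s$ vanishes nowhere. By finiteness of class numbers we may assume that
\begin{equation}\label{eq:class}
\bT(\A) = \bT(k)\cdot\Big(\bT(k_S) \times \prod\nolimits_{v \notin S} \bT(O_v)\Big).
\end{equation}
We may also assume that the geometric fibers of $s$ modulo every $v \notin S$ satisfy (3) and (4) of Proposition~\ref{prop:fibers}, with $\bH_1$ replaced by its reduction. For (4) this follows from the constructibility of geometric irreducibility~\cite[9.7.7]{EGA}. For (3), spread out the isomorphisms $Y \cong \tG/\tH$ and $\tG/\bG_1\tH \cong \Gm^r$, together with a Levi decomposition of~$\bH_1$.

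Let $O_{\Lambda}$ be the integral closure of $O_S$ in $\Lambda$, and let $n \in O_{\Lambda} \cap \Lambda^\times$. For $v \notin S$ the volume of $\cT_n(O_v)$ with respect to $\lvert\omega_s\rvert_v$ is
\[
\sigma_v(n) = q_v^{-d}\, \lvert \cT_n(\F_v) \rvert .
\]

\begin{lem}\label{lem:local.upper}
There is a function $w \geq 0$ on the square-free ideals $\fa$ of finite index in $O_\Lambda$ such that $\sum_{\fa} w(\fa)/\Nm \fa < \infty$ and, uniformly in $n$,
\[
\prod_{v \notin S} \sigma_v(n) \ll \sum_{\fa \ni n} w(\fa).
\]
\end{lem}

\begin{proof}
Let $j$ be the number of vanishing geometric coordinates of $n$ modulo~$v$. The product of the primes of $O_\Lambda$ above $v$ that contain $n$ has norm~$q_v^j$. We claim that, for a constant $c$,
\[
\sigma_v(n) \leq
\begin{cases}
1+cq_v^{-2} & \text{if } j=0,\\
1+cq_v^{-1/2} & \text{if } j=1,\\
1+c & \text{if } j \geq 2.
\end{cases}
\]
The last two cases follow from the Lang--Weil estimates~\cite{LW} for the fibers of $s$, using Proposition~\ref{prop:fibers}\,(4). If $j=0$, Lang's theorem shows that $\lvert \cT_n(\F_v) \rvert$ is the quotient of the orders of two character-free groups over~$\F_v$. The order of such a group of dimension $e$ is $q_v^e \prod_i (1-\epsilon_i q_v^{-d_i})$, with at most $e$ factors, $\lvert \epsilon_i \rvert = 1$ and $d_i \geq 2$. This proves the claim.

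Define $w(\fa)$ as a product over $v \notin S$. The factor at $v$ is $1$, $cq_v^{-1/2}$ or $c$, according as the part of $\fa$ above $v$ has norm $1$, $q_v$ or at least~$q_v^2$. The asserted inequality follows from the claim, and
\[
\sum\nolimits_\fa w(\fa)/\Nm\fa = \prod\nolimits_{v\notin S} \big(1+O(q_v^{-3/2})\big) < \infty. \qedhere
\]
\end{proof}

The form $\omega_s$ defines a Tamagawa measure on $\cT_n(\A)$, with no convergence factors. Fix a compact neighborhood $\Omega = \Omega_S \times \prod_{v \notin S} \bG_1(O_v)$ of the identity in~$\bG_1(\A)$.

\begin{lem}\label{lem:mean}
Uniformly in $n \in \Lambda^\times$ and in compact sets $R \subset \cT_n(\A)$, we have $\lvert \cT_n(k) \cap R \rvert \ll \vol(\Omega R)$.
\end{lem}

\begin{proof}
Let $y \in \cT_n(k)$ have stabilizer $\bH_y$ in~$\bG_1$. Both groups are character-free, so they are unimodular and have finite Tamagawa numbers. Weil's formula~\cite[\S2.4]{W} gives
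\[
\int_{\bG_1(\A)/\bG_1(k)} \sum_{y' \in \bG_1(k)y} 1_{\Omega R}(gy')\,dg = \Tam(\bH_y)\, \vol(\Omega R \cap \bG_1(\A)y).
\]
The number of $\bG_1(k)$-orbits in $\cT_n(k) \cap \bG_1(\A)y$ is at most the size of the set $\ker^1(k,\bH_y)$ of everywhere locally trivial classes in $H^1(k,\bH_y)$. Sansuc's formula~\cite[Th\'eor\`eme~10.1]{San}, combined with Weil's conjecture on Tamagawa numbers~\cite{Kot} and the Hasse principle for simply connected groups~\cite[Chapter~6]{PR}, states that
\[
\Tam(\bH_y)\, \lvert \ker^1(k,\bH_y) \rvert = \lvert \Pic \bH_y \rvert .
\]
As $\bH_y$ is character-free, $\Pic \bH_y$ embeds in the finite group $\Pic \bH_1$. So the Tamagawa numbers attached to the rational orbits in one adelic orbit add up to at most $\lvert \Pic \bH_1 \rvert$. Summing over all orbits, we get
\[
\int_{\bG_1(\A)/\bG_1(k)} \sum_{y \in \cT_n(k)} 1_{\Omega R}(gy)\,dg \leq \lvert \Pic \bH_1 \rvert \vol(\Omega R).
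\]
On the image of $\Omega$, which has a fixed positive measure, the integrand is at least $\lvert \cT_n(k) \cap R \rvert$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}
For each $\xi \in \Hom(\Pic X,\Z)$ choose $\tau_\xi \in \bT(k_S)$ with
\[
\prod\nolimits_{v \in S} \lvert \tau_\xi^M \rvert_v = e^{\xi(M)} \qquad \text{for all } M \in \Pic X.
\]
This is possible because $S$ contains an infinite place. By the unit theorem for tori~\cite[Chapter~5]{PR}, the cosets $\tau_\xi \bT(O_S)$, multiplied by a fixed compact set, cover~$\bT(k_S)$. The image of $\cT(k_S)$ in $X(k_S)$ is open and closed, hence compact, and $\pi$ is an open map. So there is a compact set $C \subset \cT(k_S)$ with
\[
\cT(k_S) = \bigcup\nolimits_\xi \bT(O_S)\,\tau_\xi\, C .
\]

Let $x \in \pi(Y(k))$. By Lang's theorem and Hensel's lemma, $x$ lifts to $\cT(O_v)$ for every $v \notin S$. By~\eqref{eq:class} it lifts to~$\cT(O_S)$. Hence it has a lift $y \in \cT(O_S) \cap \tau_\xi C$ for some $\xi$, and we let $\xi_x$ be one such~$\xi$. For $M \in \Pic X$, the point $y$ determines a non-zero vector in the fiber of the dual of $M$ at $x$, and $H_M(x)$ is the product of its local norms. We may take the norm at $v \notin S$ to be the one given by the model, for which the vector has norm~$1$. At $v \in S$ its norm is $\asymp \lvert \tau_\xi^M \rvert_v$. This proves~(1).

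For (2), we count the points $y \in Y(k) \cap \cT(O_S) \cap \tau_\xi C$ according to $n=s(y)$. This element lies in the set
\[
\mathcal{N}_\xi = O_\Lambda \cap \Lambda^\times \cap \delta(\tau_\xi)s(C).
\]
Since $s$ is a submersion, the intersections of the compact set $\Omega_S C$ with the fibers of $s$ over $\underline{\Lambda}(k_S)$ have bounded volume. By Proposition~\ref{prop:fibers}\,(2), the intersection of $\Omega_S\tau_\xi C = \tau_\xi \Omega_S C$ with $\cT_n(k_S)$ therefore has volume $O(e^{\xi(-K_X-D)})$. Apply Lemma~\ref{lem:mean} to
\[
R = (\tau_\xi C \cap \cT_n(k_S)) \times \prod\nolimits_{v \notin S} \cT_n(O_v),
\]
and then apply Lemma~\ref{lem:local.upper}. The number of points $y$ is
\[
\ll e^{\xi(-K_X-D)} \sum_{n \in \mathcal{N}_\xi} \prod_{v \notin S} \sigma_v(n)
\ll e^{\xi(-K_X-D)} \sum_{\fa} w(\fa)\, \lvert \mathcal{N}_\xi \cap \fa \rvert .
\]
In a number field, the number of non-zero elements that are bounded at every place by a given idele is at most a constant times the norm of the idele; see~\cite[Chapter~V, \S1]{La}. Applying this to each factor of $\Lambda$ gives $\lvert \mathcal{N}_\xi \cap \fa \rvert \ll e^{\xi(D)}/\Nm\fa$. The sum over $\fa$ then converges, and (2) follows. \qed

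\section{Arcs Attached to a Movable Class}\label{sec:arcs}

In this section we work over $\overline{\Q}$ and fix a movable~$\xi$. We change notation slightly. Now $D_1,\dots,D_r$ are distinct prime divisors on $\oX$, among which are all those disjoint from $U$ and at least one ample divisor. Let $D$ be their union. No normal crossings are assumed. The integers $m_i = \xi(D_i)$ are non-negative and not all zero.

\subsection{Families of Arcs}
A \emph{chart along $D_i$} consists of the following data:
\begin{itemize}
\item[$\circ$] a smooth irreducible affine variety $Y$ with a regular function $u$ whose scheme of zeros $E$ is a smooth prime divisor;
\item[$\circ$] an \'etale map $e \colon Y \to \oX$ that maps $E$ dominantly to~$D_i$;
\item[$\circ$] a morphism $\sigma \colon Y \smallsetminus E \to \bG$ with $\sigma(y)x_0 = e(y)$.
\end{itemize}
Given a chart, the map
\[
\varphi \colon (Y \smallsetminus E) \times \bH \to \bG, \qquad \varphi(y,h) = \sigma(y)h,
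\]
is \'etale, being the base change of $e\vert_{Y \smallsetminus E}$ along the orbit map $\bG \to U$. For a non-zero vector $v$ in a representation of $\bG$, let $\nu(v)$ be the least order along $E \times \bH$ of a coordinate of the map $(y,h)\mapsto\varphi(y,h)v$. Let $\omega$ be a non-zero right-invariant top form on~$\bG$. Then $\varphi^*\omega$ is $u^\kappa$ times a nowhere vanishing form on $Y \times \bH$, for some $\kappa \in \Z$.

\begin{lem}\label{lem:charts}
There is a chart along every~$D_i$.
\end{lem}

\begin{proof}
Let $F$ be the fraction field of the strict henselization of the local ring of $\oX$ at the generic point of~$D_i$. It has characteristic $0$ and absolute Galois group $\widehat{\Z}$, so its cohomological dimension is~$1$. By Steinberg's theorem~\cite[III.2.3]{Se1}, every torsor under a connected linear group over such a field is trivial. So the tautological point of $U(F)$ lifts to~$\bG(F)$. The lift is defined over the function field of an \'etale neighborhood of the generic point of~$D_i$. Shrinking this neighborhood gives a chart.
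\end{proof}

\subsection{A Product Formula}

\begin{prop}\label{prop:arcs}
After replacing $\xi$ by a positive multiple, there are charts $(Y_j,u_j,e_j,\sigma_j)$, $1 \leq j \leq m$, each along some $D_i$, whose invariants $\nu_j$ and $\kappa_j$ have the following properties.
\begin{enumerate}
\item $\sum_j \nu_j(v) \leq 0$ for every non-zero vector $v$ in every representation of~$\bG$.
\item If $\oX \subset \PP(V)$ is an equivariant embedding with hyperplane class $M$, and $x_0=[\eta]$, then $\sum_j \nu_j(\eta) = -\xi(M)$.
\item $\sum_j \kappa_j = \xi(K_X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with a list containing $m_i$ copies of a chart along $D_i$, for each~$i$. Let $D_{i(j)}$ be the divisor of the $j$th chart.

Call a non-zero rational function $f$ on $\bG$ an \emph{eigenfunction} if $f(gh) = \chi_f(h)f(g)$ for a character $\chi_f$ of~$\bH$. Its divisor is then the pull-back of a divisor on~$U$. Let $\Delta(f)$ be the closure of that divisor in $\oX$, with the components $D_i$ omitted. Since $\varphi_j$ is dominant, $f \circ \sigma_j$ is a well-defined non-zero rational function. Put $o_j(f) = \ord_{E_j}(f \circ \sigma_j)$. We shall arrange that
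\begin{equation}\label{eq:product}
\xi(\Delta(f)) + \sum\nolimits_j o_j(f) = 0 \qquad \text{for every eigenfunction } f.
\end{equation}

The left-hand side is a homomorphism on the multiplicative group of eigenfunctions. If $\chi_f$ is trivial, then $f$ is a rational function on $\oX$, and $o_j(f) = \ord_{D_{i(j)}} f$ because $e_j$ is \'etale. In that case the left-hand side is $\xi(\divi f)=0$. So in general it depends only on~$\chi_f$. The character group of the connected group $\bH$ embeds in that of a maximal torus. Hence, after multiplying $\xi$ by a positive integer and repeating the list accordingly, there is a cocharacter $\lambda$ of $\bH$ such that the left-hand side equals $-\langle \chi_f,\lambda \rangle$ for all~$f$. Replace $\sigma_1(y)$ by $\sigma_1(y)\lambda(u_1(y))$. This is again a chart, and $o_1(f)$ increases by $\langle \chi_f,\lambda\rangle$. Now \eqref{eq:product} holds.

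\medskip

(1) Let $v_1,\dots,v_l \in \bH v$ be a basis of the span of~$\bH v$. The map $u_j^{-\nu_j(v)}\sigma_j(y)hv$ is regular on $Y_j \times \bH$. Specializing $h$, we see that each of $\sigma_j v_1,\dots,\sigma_j v_l$ has order at least $\nu_j(v)$ along~$E_j$. The vector $v_1 \wedge \dots \wedge v_l$ spans an $\bH$-stable line. So any non-zero coordinate $f$ of the map $g \mapsto g(v_1 \wedge \dots \wedge v_l)$ is an eigenfunction, and $o_j(f) \geq l\,\nu_j(v)$. As $f$ is regular on $\bG$, the divisor $\Delta(f)$ is effective. By~\eqref{eq:product},
\[
l \sum\nolimits_j \nu_j(v) \leq \sum\nolimits_j o_j(f) = -\xi(\Delta(f)) \leq 0 .
\]

(2) Choose a linear form $z$ on $V$ that vanishes identically on none of the $D_i$, and put $f(g) = z(g\eta)$. This is an eigenfunction, and $\Delta(f)$ is the hyperplane section $z=0$. For every linear form $z'$, the quotient $z'/z$ is regular at the generic point of each~$D_i$. Hence $\nu_j(\eta) = o_j(f)$, and \eqref{eq:product} gives the claim.

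\medskip

(3) Let $q \colon \bG \to U$ be the orbit map and $\theta$ a non-zero rational top form on~$\oX$. A left-invariant top form $dh$ on $\bH$ defines a nowhere vanishing relative top form $\omega_q$ for~$q$. Right translation by $\bH$ multiplies $\omega_q$ by a character. Hence $q^*\theta \wedge \omega_q = f\omega$ for an eigenfunction $f$, and
\[
\divi \theta = \Delta(f) + \sum\nolimits_i (\ord_{D_i}\theta)\, D_i .
\]
The pull-back of $q^*\theta \wedge \omega_q$ under $\varphi_j$ is $e_j^*\theta \wedge dh$. Comparing orders along $E_j \times \bH$ gives $\ord_{D_{i(j)}}\theta = o_j(f)+\kappa_j$. Summing over $j$ and using~\eqref{eq:product}, we obtain
\[
\sum\nolimits_j \kappa_j = \sum\nolimits_i m_i \ord_{D_i}\theta + \xi(\Delta(f)) = \xi(K_X). \qedhere
\]
\end{proof}

\section{Random Walks at Split Primes}\label{sec:random}

We now prove Theorem~\ref{thm:lower}. Thus $k=\Q$, and we fix charts as in Proposition~\ref{prop:arcs}. The charts and the divisors $D_i$ are defined over a finite Galois extension $k'$ of~$\Q$. We fix models of $X$, $\bG$ and $\bH$ over $\Z$, and of the other data over the integers of $k'$, after inverting finitely many primes.

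Let $\cP$ be the set of primes in $[P,2P]$ that split completely in~$k'$. By Chebotarev's theorem, $\lvert \cP \rvert = P^{1+o(1)}$. For each $p \in \cP$ fix an embedding $k' \to \Q_p$. For large $P$, all our data are then defined over $\Z_p$, and the reduction of $E_j \times \bH$ is smooth and geometrically integral.

In this section $o(1)$ refers to $P \to \infty$ with $J$ fixed, and $P$ is always large. The constants $c,c_1,c_2,\dots$ depend on neither $J$ nor~$P$.

We identify each rational representation of $\bG$ with some $\Q^n$. We use the maximum norm $\lVert\cdot\rVert_\ell$ at primes $\ell$ and the Euclidean norm at~$\infty$, and we give exterior powers their standard bases. For $g \in \bG(\A)$ and $v \in \Q^n \smallsetminus \{0\}$ put $\lVert gv \rVert = \prod_{\ell \leq \infty} \lVert g_\ell v \rVert_\ell$. This depends on $v$ only through the line~$\Q v$.

\subsection{Single Steps}
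For $p \in \cP$ consider the set
\[
\mathcal{Y}_{j,p} = \{ (y,h) \in Y_j(\Z_p) \times \bH(\Z_p) \mid \val_p u_j(y) = 1 \},
\]
with the canonical measure coming from the smooth $\Z_p$-scheme $Y_j \times \bH$. It occupies the proportion $1-1/p$ of each residue disc over $(E_j \times \bH)(\F_p)$. By the Lang--Weil estimates, its measure is $\asymp 1/p$. Normalize this measure to have mass $1$, and let $\mu_{j,p}$ be its image in $\bG(\Q_p)$ under~$\varphi_j$. Let $dg_p$ be the right Haar measure giving $\bG(\Z_p)$ mass~$1$.

\begin{lem}\label{lem:local.lower}
Let $V=\Q^n$ be a representation of~$\bG$. There is a constant $c$ such that the following hold for all $j$ and all $p \in \cP$.
\begin{enumerate}
\item We have $\mu_{j,p} \leq c\,p^{1+\kappa_j}\,dg_p$.
\item Every $g \in \varphi_j(\mathcal{Y}_{j,p})$ changes $\lVert\cdot\rVert_p$ by a factor between $p^{-c}$ and~$p^c$.
\item Let $A>0$, and let $v \in \Z^n$ be primitive with $\lVert v \rVert_\infty \leq P^A$. Unless $p$ belongs to a set of $O_A(1)$ primes depending on $v$,
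\[
\mu_{j,p}\big(\{ g \mid \lVert gv \rVert_p \neq p^{-\nu_j(v)} \}\big) \leq c/p .
\]
\end{enumerate}
Moreover, $\nu_j$ takes only finitely many values on $V \smallsetminus \{0\}$.
\end{lem}

\begin{proof}
On $\mathcal{Y}_{j,p}$ the canonical measure equals $p^{\kappa_j}\lvert \varphi_j^*\omega \rvert_p$. The fibers of the \'etale map $\varphi_j$ have bounded size, and the mass of $\bG(\Z_p)$ under $\lvert\omega\rvert_p$ is bounded. This gives~(1). The matrix entries of $\varphi_j$ and of its inverse matrix on $V$ become regular on $Y_j \times \bH$ after multiplication by a fixed power of~$u_j$. This gives~(2).

The sets $\{\nu_j \geq i\}\cup\{0\}$ form a filtration of $V \otimes k'$ by subspaces, which proves the last assertion. Choose a basis $b_1,\dots,b_n$ adapted to this filtration, and put
\[
F_l = u_j^{-\nu_j(b_l)}\varphi_j\, b_l .
\]
These are regular vector-valued functions on $Y_j \times \bH$. For each $i$, the restrictions to $E_j \times \bH$ of those $F_l$ with $\nu_j(b_l)=i$ are linearly independent over~$k'$. They remain so modulo all large primes.

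Write $v = \sum_l z_l b_l$ and $i=\nu_j(v)$. Then $z_l=0$ whenever $\nu_j(b_l)<i$, and $z_{l_0} \neq 0$ for some $l_0$ with $\nu_j(b_{l_0})=i$. The $z_l$ are the values at $v$ of fixed linear forms over~$k'$. So they have bounded denominators, and the norm of $z_{l_0}$ is $O(P^{A[k':\Q]})$. Hence $z_{l_0}$ is a unit at all but $O_A(1)$ primes of~$\cP$. At such a prime, the function
\[
u_j^{-i}\varphi_j\, v = \sum\nolimits_l z_l\, u_j^{\nu_j(b_l)-i} F_l
\]
is integral on~$\mathcal{Y}_{j,p}$. Its reduction is a non-zero function of bounded degree on the geometrically integral variety $E_j \times \bH$ over~$\F_p$. By the Lang--Weil estimates, it vanishes on a proportion $O(1/p)$ of the rational points. Above all other points, $\lVert \varphi_j v \rVert_p = p^{-i}$. This proves~(3).
\end{proof}

\subsection{The Random Adele}
Fix a compact neighborhood $\prod_{\ell \leq \infty} \Omega_\ell$ of the identity in $\bG(\A)$, with $\Omega_\ell = \bG(\Z_\ell)$ for almost all~$\ell$. For $p \in \cP$ let $\Omega_p'$ be the set of $g \in \bG(\Z_p)$ such that the reduction of $gx_0$ does not lie on~$D$. Its measure is $1-O(1/p)$, so the product of these measures over $\cP$ is bounded below.

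Fix $J \in \N$. Choose a tuple $\bp = (p_{t,j})$ of $Jm$ distinct primes in $\cP$ uniformly at random, where $1 \leq t \leq J$ and $1 \leq j \leq m$. We call $p_{t,1},\dots,p_{t,m}$ the primes of \emph{round}~$t$. Given $\bp$, choose the components of $g \in \bG(\A)$ independently, as follows.
\begin{itemize}
\item[$\circ$] For $p=p_{t,j}$, the component $g_p$ has law~$\mu_{j,p}$.
\item[$\circ$] For every other $p \in \cP$, it is Haar distributed on~$\Omega_p'$.
\item[$\circ$] At every place $\ell \notin \cP$, it is distributed on $\Omega_\ell$ according to right Haar measure.
\end{itemize}
Let $\cG(\bp) \subset \bG(\A)$ be the product of the sets $\varphi_j(\mathcal{Y}_{j,p})$, $\Omega_p'$ and $\Omega_\ell$ from which the components are drawn. Let $dg$ be a right Haar measure on~$\bG(\A)$. We first show that $g$ is well spread modulo~$\bH(\Q)$.

\begin{lem}\label{lem:spread}
The law of $g$ is bounded by $\rho(g)\,dg$ for a function $\rho \geq 0$ satisfying
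\[
\sum_{h \in \bH(\Q)} \rho(gh) \leq P^{J\xi(K_X)+o(1)} \qquad \text{uniformly in } g \in \bG(\A).
\]
\end{lem}

\begin{proof}
Each tuple $\bp$ has probability $P^{-Jm+o(1)}$. By Lemma~\ref{lem:local.lower}\,(1) and Proposition~\ref{prop:arcs}\,(3), the conditional law of $g$ is at most $P^{J(m+\xi(K_X))+o(1)}\,dg$ on~$\cG(\bp)$. So we may take
\[
\rho = P^{J\xi(K_X)+o(1)} \sum\nolimits_{\bp} 1_{\cG(\bp)} .
\]
It remains to show that, for fixed $g$, there are $O_J(1)$ pairs $(\bp,h)$ with $gh \in \cG(\bp)$.

For such a pair, the entries of $\bp$ are exactly the primes $p \in \cP$ at which the point $g_p h x_0 = g_p x_0$ reduces into~$D$. So there are at most $(Jm)!$ possible tuples. Fix one. For $p=p_{t,j}$ we can write $g_p h = \sigma_j(y_p)h_p$ with $h_p \in \bH(\Z_p)$ and $e_j(y_p) = g_p x_0$. There are boundedly many choices for each~$y_p$. Suppose that $h$ and $h'$ give the same points~$y_p$. Then $h^{-1}h' \in \bG(\Z_p)$ for all $p \in \cP$, and $h^{-1}h' \in \Omega_\ell^{-1}\Omega_\ell$ at all other places. Thus $h^{-1}h'$ lies in a fixed compact subset of $\bG(\A)$, which contains only finitely many rational points.
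\end{proof}

\subsection{Non-Escape}
Write $\bG = \bN \rtimes \bM$ as before. Fix a representation $\bG \to \SL(V)$, $V=\Q^n$, with kernel~$\bN$. The essential point of the next result is that its exponent does not grow with the number of rounds.

\begin{prop}\label{prop:nonescape}
There is a constant $c_2$ such that, with probability $1-o(1)$, we have $\lVert gv \rVert \geq P^{-c_2}$ for all $v \in V \smallsetminus \{0\}$.
\end{prop}

\begin{proof}
For $0 \leq t \leq J$, let $g^{(t)}$ agree with $g$ at the primes of the first $t$ rounds and equal $1$ elsewhere. For a subspace $W \subset V$ of dimension $d$, let $w \in \bigwedge^d \Z^n$ be a primitive vector representing it, and put
\[
\beta_t(W) = \log_P \lVert g^{(t)} w \rVert .
\]
Here $\lVert g^{(t)} w \rVert$ is the covolume of the intersection of $W$ with the Euclidean lattice $\{v \in V \mid g^{(t)}_\ell v \in \Z_\ell^n \text{ for all primes } \ell\}$. The standard inequality for covolumes of primitive sublattices (see~\cite{St}) gives
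\begin{equation}\label{eq:submod}
\beta_t(W \cap W') + \beta_t(W+W') \leq \beta_t(W) + \beta_t(W').
\end{equation}
Also $\beta_t(0)=\beta_t(V)=0$ and $\beta_0 \geq 0$. By Lemma~\ref{lem:local.lower}\,(2), applied to the exterior powers of $V$, there is $c_1>0$ with
\begin{equation}\label{eq:step}
\lvert \beta_{t+1}(W)-\beta_t(W) \rvert \leq c_1 \qquad \text{for all $t$ and $W$}.
\end{equation}
Define
\[
\Phi_t(W) = \beta_t(W) + c_1 d(n-d), \qquad \phi_t = \min\nolimits_W \Phi_t(W),
\]
and let $\mathcal{F}_t$ be the set of subspaces $W$ with $\Phi_t(W) < \phi_t + c_1$. The minimum exists, since only finitely many $W$ have covolume below a given bound. We have $\phi_t \leq 0$ and $\phi_0=0$.

We claim that $\mathcal{F}_t$ is totally ordered by inclusion. Suppose that $W,W' \in \mathcal{F}_t$ are incomparable, of dimensions $d$ and $d'$, with intersection of dimension~$i$. Then $(d-i)(d'-i) \geq 1$, and \eqref{eq:submod} gives the contradiction
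\begin{align*}
2\phi_t &\leq \Phi_t(W \cap W') + \Phi_t(W+W') \\
&\leq \Phi_t(W)+\Phi_t(W') - 2c_1(d-i)(d'-i) < 2\phi_t .
\end{align*}
Hence $\lvert \mathcal{F}_t \rvert \leq n+1$. Every $W \in \mathcal{F}_t$ has $\beta_t(W) < c_1$, so $\lVert w \rVert_\infty \leq P^{(J+1)c_1}$ by~\eqref{eq:step}.

Now let $t<J$, and condition on the primes of the first $t$ rounds and on~$g^{(t)}$. This determines~$\mathcal{F}_t$. Each prime $p=p_{t+1,j}$ is uniformly distributed on $\cP$ with fewer than $Jm$ elements removed. By Lemma~\ref{lem:local.lower}\,(3), with conditional probability $1-o(1)$, uniformly in the conditioning, we have
\[
\lVert g_p w \rVert_p = p^{-\nu_j(w)} \qquad \text{for all $W \in \mathcal{F}_t$ and all $p=p_{t+1,j}$}.
\]
In that event Proposition~\ref{prop:arcs}\,(1) gives, for $W \in \mathcal{F}_t$,
\[
\Phi_{t+1}(W) = \Phi_t(W) - \sum\nolimits_j \nu_j(w) + o(1) \geq \phi_t - o(1).
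\]
For $W \notin \mathcal{F}_t$ we have $\Phi_{t+1}(W) \geq \phi_t$ by~\eqref{eq:step}. So $\phi_{t+1} \geq \phi_t-o(1)$.

Since $J$ is fixed, $\phi_J \geq -o(1)$ with probability $1-o(1)$. For lines this says that $\lVert g^{(J)}v \rVert \geq P^{-c_1(n-1)-o(1)}$ for all $v \neq 0$. The remaining components of $g$ lie in a fixed compact subset of $\bG(\A)$ and change norms by a bounded factor. We may therefore take $c_2=c_1n$.
\end{proof}

\begin{lem}\label{lem:reduction}
There are compact sets $C \subset \bG(\A)$ and $C_\infty \subset \bG(\R)$ with the following property. Let $t \in \N$, and let $g \in \bG(\A)$ satisfy $\lVert gv \rVert \geq e^{-t}$ for all $v \in V \smallsetminus \{0\}$. Then $g \in C\,C_\infty^{\,t}\,C\,\bG(\Q)$.
\end{lem}

\begin{proof}
Let $\bA$ be a maximal $\Q$-split torus of~$\bM$. By reduction theory~\cite{Go}, $\bM(\A) = C_0\,\bA(\R)^\circ\,\bM(\Q)$ for a compact set $C_0$, because a Siegel set is contained in a set of the form $C_0\bA(\R)^\circ$. Also $\bN(\A) = C_1\bN(\Q)$ with $C_1$ compact. As $\bN$ is normal, we can write
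\[
g = g_0\, a\, g_1 \gamma, \qquad g_0 \in C_0,\ a \in \bA(\R)^\circ,\ g_1 \in C_1,\ \gamma \in \bG(\Q).
\]
Let $v \in V$ be a weight vector of $\bA$, of weight~$\chi$. Since $\bN$ acts trivially on $V$,
\[
e^{-t} \leq \lVert g\gamma^{-1}v \rVert = \lVert g_0av \rVert \ll \chi(a).
\]
The product of the weights, with multiplicities, is trivial. Hence $\lvert \log\chi(a) \rvert \ll t$ for all weights~$\chi$. As $\bA$ acts faithfully, $a^{1/t}$ lies in a fixed compact set~$C_\infty$. Take $C=C_0 \cup C_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
Every line bundle on $X$ has a positive multiple that is $\bG$-linearizable over $\Q$; see~\cite{Br}. So a positive multiple of $L$ equals $M_1-M_2$, where $M_i$ is the hyperplane class of an equivariant embedding $X \subset \PP(V_i)$ over~$\Q$. Let $\eta_i \in V_i$ be a primitive integral vector representing~$x_0$. Then $H_{M_i}(\gamma x_0) \asymp \lVert \gamma\eta_i \rVert$ for $\gamma \in \bG(\Q)$.

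Put $t=\lceil c_2 \log P \rceil$ and $\Psi = C\,C_\infty^{\,t}\,C$. The Haar measure of the powers of a compact set grows at most exponentially, and so do the norms of their elements in any representation. Hence there is $c_3$ such that $\vol(\Psi) \leq P^{c_3}$, and such that elements of $\Psi$ change adelic norms on $V_1$ and $V_2$ by factors between $P^{-c_3}$ and~$P^{c_3}$.

Call $g \in \bigcup_{\bp}\cG(\bp)$ \emph{good} if $g \in \Psi\bG(\Q)$ and
\[
\big\lvert \log_P \lVert g\eta_i \rVert - J\xi(M_i) \big\rvert \leq 1 \qquad \text{for } i=1,2 .
\]
The first condition holds with probability $1-o(1)$, by Proposition~\ref{prop:nonescape} and Lemma~\ref{lem:reduction}. So does the second, by Lemma~\ref{lem:local.lower}\,(3) and Proposition~\ref{prop:arcs}\,(2). Let $\Gamma$ be the set of $\gamma \in \bG(\Q)$ such that $\Psi\gamma$ contains a good element.

Let $\gamma \in \Gamma$, and write $\gamma = \psi^{-1}g$ with $\psi \in \Psi$ and $g$ good. Then
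\[
\big\lvert \log_P \lVert \gamma\eta_i \rVert - J\xi(M_i) \big\rvert \leq c_3+1,
\]
which gives assertion~(2) of the theorem. At a prime $\ell<P$ we have $g_\ell \in \Omega_\ell$, and $\psi_\ell$ lies in the projection of the fixed compact set~$C\,C$. This gives~(3).

For each $x \in \Gamma x_0$ choose $\gamma_x \in \Gamma$ with $\gamma_x x_0 = x$. The good elements are covered by the sets $\Psi\gamma_x h$ with $x \in \Gamma x_0$ and $h \in \bH(\Q)$. By right invariance of the measure and Lemma~\ref{lem:spread},
\[
1-o(1) \leq \sum_{x \in \Gamma x_0} \int_\Psi \sum_{h \in \bH(\Q)} \rho(\psi\gamma_x h)\,d\psi
\leq \lvert \Gamma x_0 \rvert\, P^{J\xi(K_X)+c_3+o(1)} .
\]
This gives~(1). Theorem~\ref{thm:lower} is proved, and with it Theorem~\ref{thm:main}. \qed

\end{document}
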